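\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Lower tail of the optimal matching cost]
{On the lower tail of the optimal matching cost\\ in two dimensions}
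\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60F10, 60D05, 49Q22}
\keywords{optimal matching; Wasserstein distance; large deviations; log-correlated field}

\begin{abstract}
We consider the quadratic cost $\CC_n=nW_2^2$ of matching $n$ independent uniform points to the Lebesgue measure on the unit square or on the two-dimensional torus. Its typical size is $\frac1{4\pi}\log n$. We determine its lower tail in the whole range between the constant order and the mean: if $t\to\infty$ and $\frac1{4\pi}\log n-t\to\infty$, then
$\log\PP(\CC_n\le t)\sim-\kappa\, n\,e^{-4\pi t}$.
The constant $\kappa$ is the same for the two domains. It is expressed through the constant term in the expansion of the expected cost, whose existence we prove along the way. The main ingredient is a localization argument for Kantorovich potentials, which gives the cost up to an additive error $o(1)$ outside an event of stretched exponentially small probability.
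\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Optimal matching in two dimensions}

Let $\Omega$ be the square $[0,1]^2$ or the flat torus $\T^2=(\R/\Z)^2$, and let $X_1,\dots,X_n$ be independent uniform points in $\Omega$. This paper concerns the semi-discrete optimal matching cost
\begin{equation}\label{cost}
\CC_n=n\,W_2^2\Big(\frac1n\sum_{i=1}^n\delta_{X_i},\,dx\Big),
\end{equation}
where $W_2$ is the quadratic Wasserstein distance on $\Omega$. Our aim is to compute the probability that $\CC_n$ is atypically small. See Theorem \ref{THM:1}.

We first recall what is known on the typical behavior. Two is the critical dimension for this problem, and $\E[\CC_n]$ is of order $\log n$ by the theorem of Ajtai, Koml\'os, and Tusn\'ady \cite{AKT}; see also \cite{Tal}. By linearizing the Monge--Amp\`ere equation, Caracciolo, Lucibello, Parisi, and Sicuro \cite{CLPS} arrived at the formal picture
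\begin{equation}\label{formal}
\CC_n\approx\sum_{0<\lambda_j\lesssim n}\frac{\xi_j^2}{\lambda_j}.
\end{equation}
Here $\lambda_j$ are the eigenvalues of $-\Delta$ on $\Omega$, with the Neumann condition for the square, and $\xi_j$ are independent standard Gaussians. The right-hand side is the $L^2$-mass of a truncated log-correlated field. Ambrosio, Stra, and Trevisan \cite{AST} proved the resulting prediction $\E[\CC_n]\sim\frac1{4\pi}\log n$, and it was extended to general domains in \cite{AGoT}. The error was reduced to $O(\sqrt{\log n\log\log n})$ in \cite{AG} and, on the torus, to $O(\log\log n)$ by Goldman, Huesmann, and Otto \cite{GHO}. The fluctuations of the linearized cost were studied by Ledoux \cite{Led}.

Less is known about deviations. Results such as \cite{BO,FoG} concern the upper tail of transportation costs. As for the lower tail, $\sqrt{\CC_n}$ is a $1$-Lipschitz function of $(X_1,\dots,X_n)$, and Gaussian concentration gives $\PP(\CC_n\le\frac a{4\pi}\log n)\le n^{-c(a)}$ for $0<a<1$ and large $n$. We are not aware of an earlier result identifying the order of the logarithm of this probability.

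The model \eqref{formal} indicates that it is much smaller. Suppressing the modes with $\lambda_j\le M^2$ costs an entropy of order $M^2$ and lowers the sum by $\frac1{2\pi}\log M$. This exchange of entropy against renormalized $L^2$-mass is known from the study of log-correlated Gibbs measures; see \cite[Lemma 3.4]{OST}. It suggests a doubly exponential tail. To make this precise, however, one has to control the nonlinear cost up to an additive error $o(1)$, since an error $\eps$ changes the rate by a factor $e^{4\pi\eps}$. One also has to do so on events whose probability is almost exponentially small in $n$.

\subsection{The lower tail}

Our main result reads as follows.

\begin{theorem}\label{THM:1}
There is a constant $\kappa>0$, the same for the square and the torus, with the following property. If
\begin{equation}\label{range}
t_n\to\infty\qquad\text{and}\qquad\frac1{4\pi}\log n-t_n\to\infty,
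\end{equation}
then
\begin{equation}\label{main}
\log\PP(\CC_n\le t_n)=-\kappa\,n\,e^{-4\pi t_n}\,(1+o(1)).
\end{equation}
Moreover, $\kappa=\frac1{8\pi}e^{4\pi c_*}$, where $c_*$ is the constant in Proposition \ref{PROP:mean} below.
\end{theorem}

In particular, for $0<a<1$,
\[
\PP\Big(\CC_n\le\frac a{4\pi}\log n\Big)=\exp\big(-(\kappa+o(1))\,n^{1-a}\big),
\]
so that the speed of the large deviations varies continuously with the level $a$. We deduce Theorem \ref{THM:1} from the asymptotics of the Laplace transform.

\begin{theorem}\label{THM:2}
Let $\sigma_n\to\infty$ with $\sigma_n/n\to0$. Then, on the square and on the torus,
\begin{equation}\label{free}
-\frac1{\sigma_n}\log\E\big[e^{-\sigma_n\CC_n}\big]=\FF\Big(\frac{\sigma_n}n\Big)+o(1),
\qquad\text{where}\quad \FF(\beta)=\frac1{4\pi}\log\frac e{2\beta}+c_*.
\end{equation}
\end{theorem}

\begin{remark}
(i) Neither condition in \eqref{range} can be dropped. A set of area $1/n$ has second moment at least $1/(2\pi n^2)$ about any point, so $\PP(\CC_n\le t)=0$ for $t<\frac1{2\pi}$. At the other end, \eqref{main} would force $\PP(\CC_n\le t_n)\to1$ or a nontrivial limit, and this regime is not one of large deviations.

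(ii) Up to the value of $c_*$, \eqref{free} is the Debye--H\"uckel law for the free energy of a two-dimensional Coulomb gas at small inverse temperature.

(iii) We do not compute $c_*$ in closed form. We also do not treat the bipartite problem or exponents other than $2$. Our proof uses that the target measure can be deformed smoothly and that the cost is quadratic.
\end{remark}

\subsection{The constant term and the method of proof}

The constant $c_*$ is identified by the following intermediate result.

\begin{proposition}\label{PROP:mean}
There is $c_*\in\R$, the same for the square and the torus, such that
\[
\E[\CC_n]=\sum_{0<\lambda_j\le n}\frac1{\lambda_j}+c_*+O(n^{-\frac1{22}}).
\]
\end{proposition}

An expansion of this form was predicted in \cite{CLPS,BCC}. The best error term that we know in the literature is that of \cite{GHO}, which does not suffice for Theorem \ref{THM:1}, so we give a complete proof.

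We rescale so that the points have unit density, and denote their counting measure by $\mu$. The cost splits into a quadratic form in the long wavelengths of $\mu$ and the cost of transporting $\mu$ to its own mollification (Lemma \ref{LEM:split}). This step is a version of the quasi-orthogonality in \cite{GHO}. The main new point is that the second cost is \emph{local}. Its Kantorovich potentials are small (Lemma \ref{LEM:pot}), and hence they can be cut off and tested against the optimal plan of a smaller system (Lemma \ref{LEM:loc}). As a result, this cost is deterministic up to a negative power of the system size, for periodic, Neumann, and Dirichlet boundary conditions alike. For a different comparison of boundary conditions in higher dimensions, see \cite{HGT}.

To reach very small probabilities, we divide the domain into squares slightly larger than the screening length $\beta^{-1/2}$ and use sub- and superadditivity, as is done for the expected cost in \cite{AGoT} and for Coulomb gases in \cite{AS}. On one square, the quadratic form is computed by the sine-Gordon transformation \cite{Fro}.

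\section{Preliminary lemmas}

We write $\T_L=(\R/L\Z)^2$ and denote by $|x-y|$ the distance on a torus or on a square. For measures of equal finite mass on such a space $\mathcal O$, we set
\[
W(\mu,\nu)=W_{\mathcal O}(\mu,\nu)=\inf_\pi\int|x-y|^2\,d\pi(x,y),
\]
where $\pi$ has marginals $\mu$ in $x$ and $\nu$ in $y$. Then $W^{1/2}$ satisfies the triangle inequality. Densities are identified with measures, and $\bar\mu$ is the mass of $\mu$ divided by the area. If $\mu$ is the counting measure of the points $\sqrt nX_i$ in $\sqrt n\,\Omega$, then
\begin{equation}\label{scale}
\CC_n=n^{-1}W(\mu,1).
\end{equation}
On $\T_L$, we put $\widehat\mu(k)=\int e^{-ik\cdot x}d\mu$ for $k\in\frac{2\pi}L\Z^2$.

\subsection{Deterministic estimates}

\begin{lemma}\label{LEM:basic}
\textup{(i)} Let $\nu\ge0$ and $\nu'\ge c>0$ be densities with $\nu-\nu'=\Div J$, where in the case of a square everything is extended by zero to $\R^2$. Then $W(\nu,\nu')\le4c^{-1}\|J\|_{L^2}^2$. In particular, for densities of equal mass on $\T_L$,
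\[
W(\nu,\nu')\le4c^{-1}\|\nu-\nu'\|_{\dot H^{-1}}^2\le c^{-1}L^2\|\nu-\nu'\|_{L^2}^2.
\]
\textup{(ii)} Let $\Phi$ be a $C^2$ function on $\T_L$ or $\R^2$ whose Hessian has operator norm at most $\delta$, and let $S(y)=y+\nabla\Phi(y)$. Then
\begin{equation}\label{shift}
|x-S(y)|^2\le(1+\delta)|x-y|^2+2\Phi(y)-2\Phi(x)+|\nabla\Phi(y)|^2.
\end{equation}
\end{lemma}

\begin{proof}
Part (i) is Peyre's inequality \cite{Pey}. It follows from the Benamou--Brenier formula along $(1-t)\nu'+t\nu\ge(1-t)c$. For (ii), let $v$ be a shortest representative of $y-x$. The left-hand side is at most $|v+\nabla\Phi(y)|^2$, and Taylor's formula gives $2v\cdot\nabla\Phi(y)\le2\Phi(y)-2\Phi(x)+\delta|v|^2$.
\end{proof}

We use Brenier's theorem on the torus \cite{CE} in the following form. Let $\mu$ be a finite measure and $\rho$ a density of the same mass on $\T_L$. The optimal plan $\pi$ is unique, and there are $2L$-Lipschitz potentials $f,g$ such that
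\begin{equation}\label{dual}
f(x)+g(y)\le|x-y|^2\quad\text{for all }x,y,\qquad\text{with equality $\pi$-a.e.}
\end{equation}
The function $|y|^2-g(y)$ is convex on $\R^2$. The plan $\pi$ is the image of $\rho$ under $y\mapsto(T(y),y)$, where $T(y)=y-\frac12\nabla g(y)$, and $W(\mu,\rho)=\frac14\int|\nabla g|^2\rho$. We normalize $\int g\,dy=0$, which determines $g$ when $\rho>0$. The next bound is standard; compare \cite{AGlT}.

\begin{lemma}\label{LEM:sup}
We have $\|\nabla g\|_{L^\infty}^4\le C\|\nabla g\|_{L^2}^2$.
\end{lemma}

\begin{proof}
Let $v=T(y)-y$ at a point of differentiability, so that $|v|\le L$. Since $T$ is monotone, for almost every $z$ with $|z-\frac v2|\le\frac18|v|$ we have
\[
\big(T(y+z)-(y+z)\big)\cdot z\ge v\cdot z-|z|^2\ge\tfrac{15}{64}|v|^2.
\]
Hence $\frac12|\nabla g|\ge\frac38|v|$ on a disc of radius $\frac18|v|$, and this disc embeds in $\T_L$.
\end{proof}

For a measure $\mu$ on a closed square $Q$, we define the Neumann and Dirichlet costs
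\[
\NN_Q(\mu)=W_Q(\mu,\bar\mu),\qquad
\DD_Q(\mu)=\sup\Big\{\int_QF\,d\mu+\int_QG\,dy\Big\}.
\]
The supremum is over $F,G\in C(Q)$ that vanish on $\partial Q$ and satisfy $F(x)+G(y)\le|x-y|^2$ on $Q\times Q$. Thus $\DD_Q\ge0$, and $\DD_Q$ is lower semicontinuous in $\mu$. It is a dual form of the boundary transport cost of \cite{FG,AGoT}.

\begin{lemma}\label{LEM:super}
Let $\T_L$ be tiled by the squares $Q_i$ of a regular grid, and let $\mu$ have mass $L^2$. Then $W_{\T_L}(\mu,1)\ge\sum_i\DD_{Q_i}(\mu|_{Q_i})$.
\end{lemma}

\begin{proof}
Glue admissible pairs on the $Q_i$ into a pair $(F,G)$ on $\T_L$, and let $d$ be the distance to the grid. Since $F$ and $G$ vanish on the grid, we have $F\le d^2$ and $G\le d^2$. If a shortest path from $x$ to $y$ meets the grid, then $F(x)+G(y)\le(d(x)+d(y))^2\le|x-y|^2$. Otherwise the path stays in one square, and the same bound holds by admissibility. Now integrate against any plan.
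\end{proof}

\subsection{Probabilistic estimates}

Let $L$ be a large parameter. For a random variable $X$ and a number $Y>0$, we write $X\prec Y$, or $X=O_\prec(Y)$, if there is $C$ such that
\[
\|X\|_{L^p(\PP)}\le(Cp\log L)^C\,Y\qquad\text{for all }p\ge1,
\]
uniformly in $L$ and in all other parameters. An event is \emph{negligible} if its probability is at most $\exp(-L^c)$ for some $c>0$ and all large $L$. We use the following facts without further mention.

\begin{itemize}
\item By the H\"older and Minkowski inequalities, bounds of this type may be multiplied, summed, and integrated.
\item If $X\prec Y$ and $\eps>0$, then $\{|X|>L^\eps Y\}$ is negligible.
\item If $X\prec L^C$ and $B$ is negligible, then $X\ind_B\prec L^{-A}$ for every $A$. All costs, energies, and potentials below are bounded by a power of $L$ times a power of one plus the number of points. It is therefore enough to estimate them outside negligible events.
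\item Both notions are preserved under conditioning on an event of probability at least $c/L$. For $\prec$, it suffices to consider $p\ge\log L$.
\end{itemize}

We call a random measure $\mu$ on $\T_L$ \emph{regular} if
\begin{equation}\label{reg}
\int F\,d(\mu-dx)\prec\|F\|_{L^2}+\|F\|_{L^\infty}
\end{equation}
uniformly over bounded deterministic $F$. A Poisson process, always of unit intensity, is regular by Bernstein's inequality. So is the even reflection to $\T_{2L}$ of a Poisson process on $[0,L]^2$. The restriction of a regular measure to a square of side $\ell\ge L^{1/2}$, viewed as a measure on $\T_\ell$, is again regular.

Fix a smooth radial probability density $\eta$ supported in the unit disc with $\widehat\eta\ge0$, and set $\eta_r=r^{-2}\eta(\cdot/r)$. We associate with $\mu$ the functions $\rho$ and $\phi$ given by
\begin{equation}\label{rho}
\rho=\eta_r*\mu,\qquad-\Delta\phi=\rho-\bar\mu,\qquad\int\phi\,dx=0.
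\end{equation}

\begin{lemma}\label{LEM:apriori}
Let $\mu$ be regular on $\T_L$ and $L^{1/2}\le r\le L/8$. Then $\bar\mu-1\prec L^{-1}$, $\widehat\mu(k)\prec L$ for $k\ne0$, and
\begin{gather}
\|\nabla^j\phi\|_{L^\infty}\prec r^{1-j}\quad(j=1,2,3),\qquad\|\rho-1\|_{L^\infty}\prec r^{-1},\label{ap1}\\
W(\mu,\bar\mu)+W(\mu,\rho)\prec L^2.\label{ap2}
\end{gather}
\end{lemma}

\begin{proof}
The first two claims are instances of \eqref{reg}. For $1\le j\le4$, we have $\nabla^j\phi=K_j*(\mu-dx)$, where $K_j$ has mean zero and $|\widehat K_j(k)|\le|k|^{j-2}\widehat\eta(rk)$. Hence $\|K_j\|_{L^2}+\|K_j\|_{L^\infty}\le Cr^{1-j}\log L$, and $\nabla^j\phi(x)\prec r^{1-j}$ for each $x$. To pass to the supremum, use Sobolev's inequality on discs of radius $r$:
\begin{equation}\label{sob}
\|F\|_{L^\infty}^p\le C^pr^{-2}\int\big(|F|^p+r^p|\nabla F|^p\big)dx,\qquad p\ge3,
\end{equation}
and take $p\ge\log L$. This proves \eqref{ap1}. Next, $W(\mu,\eta_1*\mu)\le\mu(\T_L)$ and
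\[
\|\eta_1*\mu-\bar\mu\|_{\dot H^{-1}}^2=L^{-2}\sum_{k\ne0}\frac{\widehat\eta(k)^2|\widehat\mu(k)|^2}{|k|^2}\prec L^2,\qquad
\|\rho-\bar\mu\|_{\dot H^{-1}}^2=\|\nabla\phi\|_{L^2}^2\prec L^2.
\]
Thus \eqref{ap2} follows from Lemma \ref{LEM:basic}(i) and the triangle inequality.
\end{proof}

\section{Asymptotics of the lower tail}

Here we prove the results stated in the introduction, assuming Lemma \ref{LEM:split} and Proposition \ref{PROP:dec}. These two statements are proved in Section \ref{SEC:aux}.

\subsection{Two-scale decomposition}

Let $b=2\widehat\eta-\widehat\eta^{\,2}$. This is a radial Schwartz function with $0\le b\le1$ and $1-b(\xi)\le C\min(|\xi|^2,1)$. We also regard it as a function of $|\xi|$. With the notation \eqref{rho}, the long-wavelength energy on $\T_L$ is
\begin{equation}\label{H}
H(\mu)=2\int\phi\,d(\mu-\bar\mu)-\|\nabla\phi\|_{L^2}^2=L^{-2}\sum_{k\ne0}\frac{b(rk)}{|k|^2}|\widehat\mu(k)|^2.
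\end{equation}

\begin{lemma}\label{LEM:split}
Let $\mu$ be regular on $\T_L$ and $L^{1/2}\le r\le L/8$. Then
\[
W(\mu,\bar\mu)=W(\mu,\rho)+H(\mu)+O_\prec(L^3r^{-2}).
\]
\end{lemma}

We need the analogues of $H$ on $Q=[0,L]^2$. Let
\[
\Lambda_T=2\pi\Z^2\setminus\{0\},\qquad\Lambda_N=\pi\Z_{\ge0}^2\setminus\{0\},\qquad\Lambda_D=\pi\Z_{\ge1}^2.
\]
In the Neumann case, $\psi_p$ denotes the $L^2(Q)$-normalization of $\cos(p_1x_1/L)\cos(p_2x_2/L)$. In the Dirichlet case, the cosines are replaced by sines. With $R=L/r$, put
\[
H_\bullet(\mu)=L^2\sum_{p\in\Lambda_\bullet}\frac{b(p/R)}{|p|^2}\Big(\int_Q\psi_p\,d(\mu-dx)\Big)^2,\qquad\bullet\in\{N,D\}.
\]
Finally, for a Poisson process $\mu$ on $\T_\ell$, define the mean local cost
\[
\omega(\ell,r)=\ell^{-2}\,\E\big[W_{\T_\ell}(\mu,\eta_r*\mu)\big].
\]

\begin{proposition}\label{PROP:dec}
Let $\mu$ be a Poisson process on $Q=[0,L]^2$. Let $r=L^{2/3}$, $L^{4/5}\le\ell\le L^{9/10}$, and $\omega=\omega(\ell,r)$. Then
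\begin{align}
W_{\T_L}(\mu,\bar\mu)&=L^2\omega+H(\mu)+O_\prec(L^{19/10}),\label{decT}\\
\NN_Q(\mu)&=L^2\omega+H_N(\mu)+O_\prec(L^{19/10}).\label{decN}
\end{align}
For $\ell=L^{5/6}$, we also have
\begin{equation}\label{decD}
\DD_Q(\mu)\ge L^2\omega+H_D(\mu)-O_\prec(L^{19/10}).
\end{equation}
\end{proposition}

By conditioning on the number of points, the same estimates hold for $n'$ independent uniform points in $Q$ whenever $|n'-L^2|<1$.

\subsection{Proof of Proposition \ref{PROP:mean}}

For $\bullet\in\{T,N\}$, the number of $p\in\Lambda_\bullet$ with $|p|\le t$ is $\frac{t^2}{4\pi}+O(t)$. Hence there are constants $c_\bullet$ such that
\begin{equation}\label{lat1}
\sum_{p\in\Lambda_\bullet,\,|p|\le t}|p|^{-2}=\frac1{2\pi}\log t+c_\bullet+O(t^{-1}),\qquad t\ge1.
\end{equation}
Summation by parts then gives
\begin{equation}\label{lat2}
h_\bullet(R):=\sum_{p\in\Lambda_\bullet}\frac{b(p/R)}{|p|^2}=I(R)+c_\bullet+O(R^{-1}),
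\end{equation}
where, for some constant $B$,
\[
I(R):=\frac1{2\pi}\int_1^\infty b(t/R)\frac{dt}t=\frac1{2\pi}\log R+B+O(R^{-1}).
\]

Let $u(L)=L^{-2}\E[W_{\T_L}(\mu,\bar\mu)]$ for a Poisson process, and let $r,\ell$ be as in Proposition \ref{PROP:dec}. We take expectations in \eqref{decT}, and in Lemma \ref{LEM:split} applied on $\T_\ell$ with the same $r$. This yields
\begin{equation}\label{uL}
u(L)=\omega+h_T(L/r)+O(L^{-1/11}),\qquad u(\ell)=\omega+h_T(\ell/r)+O(L^{-1/11}).
\end{equation}
Since $r/\ell\le L^{-2/15}$, the function $v(L)=u(L)-\frac1{2\pi}\log L$ satisfies
\begin{equation}\label{cauchy}
|v(L)-v(\ell)|\le CL^{-1/11}\qquad\text{whenever}\quad\tfrac{10}9\le\tfrac{\log L}{\log\ell}\le\tfrac54.
\end{equation}
As $(\frac{10}9)^2<\frac54$, every number that is at least $\frac{10}9$ equals $q^J$ for some $q\in[\frac{10}9,\frac54]$ and some integer $J\ge1$. Summing \eqref{cauchy} along $L,L^q,\dots,L^{q^J}$, we get $|v(L')-v(L)|\le CL^{-1/11}$ for all $L'\ge L^{10/9}$. Thus $v$ has a finite limit, which we write as $c_*+c_T$, and $v(L)=c_*+c_T+O(L^{-1/11})$. From \eqref{lat2} and \eqref{uL}, we conclude that
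\begin{equation}\label{omega}
\omega+I(R)=\frac1{2\pi}\log L+c_*+O(L^{-1/11}),\qquad R=L/r.
\end{equation}

Now take $n$ independent uniform points and $L=\sqrt n$. Then $\E[H]=L^2h_T(R)$ and $\E[H_N]=L^2h_N(R)$. By \eqref{scale} together with \eqref{decT} or \eqref{decN},
\[
\E[\CC_n]=\omega+h_\bullet(R)+O(L^{-1/11})=\frac1{2\pi}\log L+c_\bullet+c_*+O(L^{-1/11}).
\]
In view of \eqref{lat1}, this is the claim. \qed

\subsection{The Laplace transform on one square}

\begin{lemma}\label{LEM:box}
Let $Q=[0,L]^2$ with $L$ large, $1\le s\le(\log L)^3$, and $\beta=s/L^2$.

\textup{(i)} If $\mu$ consists of $n'$ independent uniform points, $|n'-L^2|<1$, then
\[
-\log\E\big[e^{-\beta\NN_Q(\mu)}\big]\le s\FF(\beta)+C\sqrt s.
\]

\textup{(ii)} If $\mu$ is a Poisson process, then
\[
-\log\E\big[e^{-\beta\DD_Q(\mu)}\big]\ge s\FF(\beta)-C\sqrt s.
\]
\end{lemma}

\begin{proof}
Take $r=L^{2/3}$, $\ell=L^{5/6}$, and $R=L^{1/3}$. Let $\bullet=N$ in case (i) and $\bullet=D$ in case (ii). All terms $o(1)$ below are uniform in $s$.

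\smallskip\noindent
$\bullet$ {\bf Step 1: Gaussian representation.}
With independent standard Gaussians $\xi_p$, define
\[
\Gamma=L\sum_{p\in\Lambda_\bullet}\frac{\sqrt{b(p/R)}}{|p|}\,\xi_p\psi_p,
\qquad\text{so that}\qquad
e^{-\beta H_\bullet}=\E_\xi\exp\Big(i\sqrt{2\beta}\int\Gamma\,d(\mu-dx)\Big).
\]
The variables $\Gamma(x)$ and $r\nabla\Gamma(x)$ have variance $O(\log L)$. By \eqref{sob}, $\|\Gamma\|_{L^\infty}\le L^{1/10}$ outside a negligible event, and there $L^2\beta^{3/2}\|\Gamma\|_{L^\infty}^3=o(1)$. For fixed $\Gamma$, the expectation over $\mu$ of the last exponential is
\[
\Big(L^{-2}\int_Qe^{i\sqrt{2\beta}\,\Gamma}dx\Big)^{n'}
\qquad\text{or}\qquad
\exp\int_Q\big(e^{i\sqrt{2\beta}\,\Gamma}-1-i\sqrt{2\beta}\,\Gamma\big)dx
\]
in cases (i) and (ii), respectively. In case (i), we used $\int\Gamma=0$. Both expressions have modulus at most $1$, and both equal $(1+o(1))\exp(-\beta\|\Gamma\|_{L^2}^2)$ outside the negligible event. Moreover,
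\[
\E_\xi\big[e^{-\beta\|\Gamma\|_{L^2}^2}\big]=e^{-\Sigma},\qquad
\Sigma=\frac12\sum_{p\in\Lambda_\bullet}\log\Big(1+\frac{2s\,b(p/R)}{|p|^2}\Big)\le C(\log L)^4.
\]
A negligible event has probability $o(e^{-\Sigma})$. Therefore
\begin{equation}\label{SG}
\E\big[e^{-\beta H_\bullet}\big]=(1+o(1))e^{-\Sigma}.
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 2: Evaluation of $\Sigma$.}
Let $U(p)=\frac12\log(1+2s/|p|^2)$. For $t\ge0$, we have $0\le\log(1+bt)-b\log(1+t)\le(1-b)t^2$. Hence we may replace the summand of $\Sigma$ by $b(p/R)U(p)$, with total error $O(s^2/R)=o(1)$.

We next compare the sum with an integral. The points on the coordinate axes contribute $O(\sqrt s)$, and so does the integral of $U$ over the cell at the origin. On the remaining cells, we use
\[
|\nabla U(p)|=\frac{2s}{|p|(|p|^2+2s)},\qquad
|\nabla[b(p/R)]|\,U(p)\le\frac{Cs}{(R+|p|)|p|^2}.
\]
These sum to $O(\sqrt s)$ and $o(1)$, respectively. It follows that
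\[
\Sigma=\frac1{4\pi^2}\int_{\R^2}b(p/R)U(p)\,dp+O(\sqrt s).
\]
Let $V(p)=U(p)-s|p|^{-2}\ind_{\{|p|>1\}}$. Polar coordinates give $\int V=\pi s(1-\log2s)$, and we have $\int(1-b(p/R))|V|\,dp=O(s^2/R)$. Thus $\Sigma=sI(R)+\frac s{4\pi}\log\frac e{2s}+O(\sqrt s)$. By \eqref{omega},
\begin{equation}\label{Sigma}
s\omega+\Sigma=s\FF(\beta)+O(\sqrt s).
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 3: Conclusion.}
Outside a negligible event $B_0$, the errors in \eqref{decN} and \eqref{decD} are at most $L^{39/20}$, and $\beta L^{39/20}=o(1)$. Since $H_N\ge0$ and $\DD_Q\ge0$, we obtain
\begin{align*}
\E[e^{-\beta\NN_Q}]&\ge e^{-s\omega-o(1)}\big(\E[e^{-\beta H_N}]-\PP(B_0)\big),\\
\E[e^{-\beta\DD_Q}]&\le e^{-s\omega+o(1)}\,\E[e^{-\beta H_D}]+\PP(B_0).
\end{align*}
As $s\omega+\Sigma\le C(\log L)^4$, the terms $\PP(B_0)$ are of lower order. The lemma follows from \eqref{SG} and \eqref{Sigma}.
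\end{proof}

\subsection{Proofs of Theorems \ref{THM:1} and \ref{THM:2}}

Write $\sigma=\sigma_n$ and $\beta=\sigma/n$. By \eqref{scale}, $\sigma\CC_n=\beta W(\mu,1)$. For a given configuration, the cost on the torus is at most the cost on the square. It therefore suffices to bound the Laplace transform from below on the square and from above on the torus. In both cases, we divide the rescaled domain into $M=m^2$ squares $Q_i$ of side $L=\sqrt n/m$.

\medskip\noindent
$\bullet$ {\bf Part 1: Lower bound on the Laplace transform.}
We suppress the fluctuations above the scale $L$ by prescribing the number of points in each square. Let
\[
L_0=\beta^{-1/2}\log(1/\beta),\qquad m=\max(1,\lfloor\sqrt n/L_0\rfloor),\qquad s=\beta L^2=\sigma/M.
\]
If $m=1$, then $s=\sigma\le4(\log n)^2$. If $m\ge2$, then $L_0\le L\le2L_0$, and $s$ is comparable to $(\log L)^2$. In either case, $L\to\infty$, $s\to\infty$, and $s\le C(\log L)^2$.

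Number the squares so that consecutive ones share a side. Let $A_0$ be the event that each $Q_i$ contains exactly $n_i=\lfloor iL^2\rfloor-\lfloor(i-1)L^2\rfloor$ points. If $m=1$, then $\PP(A_0)=1$. If $m\ge2$, we view the counts as independent Poisson variables conditioned on their sum, which gives $\PP(A_0)\ge(c/L)^M$. In both cases, $\log\PP(A_0)=o(\sigma)$.

Set $\nu=\sum_in_iL^{-2}\ind_{Q_i}$. Then
\[
\nu-1=\sum_{i<M}\big(\lfloor iL^2\rfloor-iL^2\big)L^{-2}(\ind_{Q_i}-\ind_{Q_{i+1}}).
\]
The $i$th term is the divergence of a field supported in $Q_i\cup Q_{i+1}$ and bounded by $1/L$. Hence $W(\nu,1)\le CM$ by Lemma \ref{LEM:basic}(i). On $A_0$, the triangle inequality gives
\[
W(\mu,1)\le(1+L^{-1})\sum_i\NN_{Q_i}(\mu|_{Q_i})+CLM.
\]
Conditionally on $A_0$, the squares carry independent uniform samples. We apply Lemma \ref{LEM:box}(i) with $(1+L^{-1})\beta$ in place of $\beta$. Since $\beta LM=\sigma/L$, $M\sqrt s=\sigma/\sqrt s$, and $\FF(\beta)=O(\log L)$, we obtain
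\[
-\log\E[e^{-\sigma\CC_n}]\le\sigma\big(\FF(\beta)+o(1)\big).
\]

\medskip\noindent
$\bullet$ {\bf Part 2: Upper bound on the Laplace transform.}
Fix $s_0\ge1$ and let $m=\lfloor\sqrt{\sigma/s_0}\rfloor$, so that $M\to\infty$ and $L\to\infty$. Put $\beta'=\beta M/(M-1)$ and $s'=\beta'L^2=\sigma/(M-1)$. Then $s'\ge s_0$ and $s'\to s_0$. By Lemma \ref{LEM:super} and H\"older's inequality,
\[
\E[e^{-\beta W(\mu,1)}]\le\prod_{i=1}^M\Big(\E\exp\Big(-\beta'\sum_{j\ne i}\DD_{Q_j}\Big)\Big)^{1/M}.
\]
The law of the configuration outside $Q_i$ has a density with respect to the Poisson law. This density is at most
\[
\frac{\max_j\PP(\mathrm{Poisson}(n/M)=j)}{\PP(\mathrm{Poisson}(n)=n)}\le C\sqrt M.
\]
Under the Poisson law, the squares are independent. Thus Lemma \ref{LEM:box}(ii) yields
\begin{align*}
-\log\E[e^{-\sigma\CC_n}]&\ge(M-1)\big(s'\FF(\beta')-C\sqrt{s'}\big)-\log(C\sqrt M)\\
&\ge\sigma\big(\FF(\beta)-Cs_0^{-1/2}-o(1)\big).
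\end{align*}
Letting $s_0\to\infty$ completes the proof of Theorem \ref{THM:2}.

\medskip\noindent
$\bullet$ {\bf Part 3: The tail probability.}
Let $a_n=ne^{-4\pi t_n}$ and $Y_n=t_n-\CC_n$. By \eqref{range}, $a_n\to\infty$ and $a_n/n\to0$. For $\theta>0$, Theorem \ref{THM:2} with $\sigma_n=\theta a_n$ gives
\[
\frac1{a_n}\log\E[e^{\theta a_nY_n}]\longrightarrow\Theta(\theta):=\frac\theta{4\pi}\log\frac{2\theta}e-c_*\theta.
\]
We have $\Theta'(\theta_*)=0$ at $\theta_*=\frac12e^{4\pi c_*}$, and $\Theta(\theta)-\theta\Theta'(\theta)=-\frac\theta{4\pi}$. Markov's inequality at $\theta_*$ shows that
\[
\limsup_{n\to\infty}a_n^{-1}\log\PP(Y_n\ge0)\le-\frac{\theta_*}{4\pi}=-\kappa.
\]
For the converse, fix $\theta>\theta_*$ and tilt the law by $e^{\theta a_nY_n}$. Since $\Theta$ is differentiable at $\theta$, the exponential Markov inequality shows that $Y_n\to\Theta'(\theta)>0$ in probability under the tilted law. Hence, for every $\eps>0$,
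\[
\liminf_{n\to\infty}a_n^{-1}\log\PP\big(0\le Y_n\le\Theta'(\theta)+\eps\big)\ge\Theta(\theta)-\theta(\Theta'(\theta)+\eps).
\]
Sending $\eps\to0$ and $\theta\downarrow\theta_*$ proves Theorem \ref{THM:1}. \qed

\section{Proofs of the auxiliary results}\label{SEC:aux}

\subsection{Splitting off the long wavelengths}

We begin with a computation of push-forwards. Suppose that
\[
\|\nabla^j\Phi\|_{L^\infty}\prec r^{1-j}\quad(j=1,2,3),\qquad\|\nu-1\|_{L^\infty}\prec r^{-1},\qquad\|\nabla\nu\|_{L^\infty}\prec r^{-2}.
\]
Outside a negligible event, $S=\mathrm{id}+\nabla\Phi$ is a diffeomorphism. The density of $S_\#\nu$ at $S(y)$ is then
\[
\frac{\nu(y)}{\det(\mathrm{Id}+\nabla^2\Phi(y))}=\nu(y)-\Delta\Phi(y)+O_\prec(r^{-2}).
\]
Replacing $y$ by $S(y)$ on the right changes it by $O_\prec(r^{-2})$, uniformly in $y$. Therefore, outside the same event,
\begin{equation}\label{push}
\|S_\#\nu-(\nu-\Delta\Phi)\|_{L^\infty}\prec r^{-2}.
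\end{equation}

\begin{proof}[Proof of Lemma \ref{LEM:split}]
We take $(\nu,\Phi)=(\bar\mu,\phi)$ or $(\nu,\Phi)=(\rho,-\phi)$, so that $\nu'=\nu-\Delta\Phi$ equals $\rho$ or $\bar\mu$, respectively. Integrating \eqref{shift} against the optimal plan for $(\mu,\nu)$ and using Lemma \ref{LEM:apriori}, we get
\begin{equation}\label{sp1}
W(\mu,S_\#\nu)\le W(\mu,\nu)+2\int\Phi\,d(\nu-\mu)+\|\nabla\Phi\|_{L^2}^2+O_\prec(L^2r^{-1}).
\end{equation}
By \eqref{push} and Lemma \ref{LEM:basic}(i), $W(S_\#\nu,\nu')\prec L^4r^{-4}$. Since $r^2\ge L$, the triangle inequality and \eqref{ap2} allow us to replace $S_\#\nu$ by $\nu'$ in \eqref{sp1}, with an error $O_\prec(L^3r^{-2})$.

For the first choice, the two middle terms in \eqref{sp1} add up to $-H(\mu)$. For the second, they add up to $H(\mu)$, because $\int\phi\,(\rho-\bar\mu)\,dx=\|\nabla\phi\|_{L^2}^2$. The two resulting inequalities prove the lemma.
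\end{proof}

\subsection{Locality of the short-wavelength cost}

For the problem $(\mu,\bar\mu)$, the potential is typically of size $L$. The next lemma shows that for $(\mu,\rho)$ it is only of size $r$ on average.

\begin{lemma}\label{LEM:pot}
Let $\mu$ be regular on $\T_L$ and $L^{1/2}\le r\le L/8$. The potential $g$ for $(\mu,\rho)$ satisfies
\[
\|\nabla g\|_{L^2}\prec L,\qquad\|\nabla g\|_{L^\infty}\prec L^{1/2},\qquad\|g\|_{L^2}\prec rL.
\]
\end{lemma}

\begin{proof}
We may assume $\frac12\le\rho\le2$. The first bound follows from \eqref{ap2}, and the second from Lemma \ref{LEM:sup}. Let $e_k(y)=e^{-ik\cdot y}$. Since $T_\#\rho=\mu$, Taylor's formula gives
\[
(1-\widehat\eta(rk))\,\widehat\mu(k)=\int(e_k\circ T-e_k)\rho\,dy=-\frac12\int\nabla e_k\cdot\nabla g\,\rho\,dy+O\big(|k|^2W(\mu,\rho)\big).
\]
The left-hand side is $O_\prec(r^2|k|^2L)$. Replacing $\rho$ by $1$ in the last integral produces an error $O_\prec(|k|L^2/r)$, and $\int\nabla e_k\cdot\nabla g\,dy=|k|^2\widehat g(k)$. As $L\le r^2$, we find
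\[
|\widehat g(k)|\prec r^2L+\frac{L^2}{r|k|},\qquad k\ne0.
\]
There are $O(L^2/r^2)$ frequencies with $0<|k|\le1/r$, and the sum of $|k|^{-2}$ over them is $O(L^2\log L)$. Hence
\[
\|g\|_{L^2}^2\le L^{-2}\sum_{0<|k|\le1/r}|\widehat g(k)|^2+r^2\|\nabla g\|_{L^2}^2\prec r^2L^2+L^4r^{-2}\le2r^2L^2.\qedhere
\]
\end{proof}

From now on, $r=L^{2/3}$ and $L^{4/5}\le\ell\le L^{9/10}$. Let $\mu$ be regular on $\T=\T_L$ or $\T=\T_{2L}$, and let $\pi,f,g$ be the plan and the potentials for $(\mu,\rho)$.

For $z\in\T$, we view the square of side $\ell$ centered at $z$ as a copy of $\T_\ell$. Let $\mu_z$ be the restriction of $\mu$ to it, and let $\rho_z=\eta_r*\mu_z$, the convolution being taken on $\T_\ell$. Denote by $\pi_z,f_z,g_z$ the plan and the potentials for $(\mu_z,\rho_z)$, and by $W_z$ the cost.

Fix a smooth probability density $\zeta$ supported in $B(0,\frac18)$, and put $\zeta_z(x)=\ell^{-2}\zeta((x-z)/\ell)$. We compare the two cost densities
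\[
\EE_z=\int\zeta_z(x)|x-y|^2d\pi,\qquad\EE_z'=\int\zeta_z(x)|x-y|^2d\pi_z.
\]
Note that $\int_\T\EE_z\,dz=W(\mu,\rho)$ and $\EE_z'\le C\ell^{-2}W_z\prec1$.

\begin{lemma}\label{LEM:loc}
We have $\int_\T|\EE_z-\EE_z'|\,dz\prec L^2r/\ell$.
\end{lemma}

\begin{proof}
Fix $z$ and let $B_z=B(z,\ell/4)$. On $B_z$, we have $\mu_z=\mu$ and $\rho_z=\rho$, and the distances of both tori are Euclidean. By Lemma \ref{LEM:pot}, outside a negligible event, $\rho\le2$ and both plans move mass by less than $\ell/8$. Thus, for either plan, any pair with $x$ or $y$ in $\supp\zeta_z$ lies in $B_z\times B_z$.

It follows that, for both $\gamma=\pi$ and $\gamma=\pi_z$,
\[
\int\zeta_zf\,d\mu+\int\zeta_zg\,\rho\,dy=\int\zeta_z(x)\big(f(x)+g(y)\big)d\gamma+\mathcal R(g,\gamma),
\]
where $\mathcal R(g,\gamma)=\int(\zeta_z(y)-\zeta_z(x))g(y)\,d\gamma$. In \eqref{dual}, we have equality for $\gamma=\pi$ and an inequality for $\gamma=\pi_z$. This gives the first of the following two bounds, and the same argument with $(f_z,g_z)$ gives the second:
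\[
\EE_z+\mathcal R(g,\pi)\le\EE_z'+\mathcal R(g,\pi_z),\qquad
\EE_z'+\mathcal R(g_z,\pi_z)\le\EE_z+\mathcal R(g_z,\pi).
\]
Let $w_z=\int_{y\in B_z}|x-y|^2d\pi$. Since $|\nabla\zeta_z|\le C\ell^{-3}$, the Cauchy--Schwarz inequality yields
\[
|\EE_z-\EE_z'|\le C\ell^{-3}\big(\|g\|_{L^2(B_z)}+\|g_z\|_{L^2}\big)\big(w_z+W_z\big)^{1/2}.
\]
By \eqref{ap2} and Lemma \ref{LEM:pot}, applied on both tori,
\[
\int_\T\big(\|g\|_{L^2(B_z)}^2+\|g_z\|_{L^2}^2\big)dz\prec r^2\ell^2L^2,\qquad\int_\T(w_z+W_z)\,dz\prec\ell^2L^2.
\]
The lemma follows from the Cauchy--Schwarz inequality in $z$. The exceptional events are negligible uniformly in $z$, so their contribution is controlled by Minkowski's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:dec}}

Let $\mu$ be a Poisson process on $Q=[0,L]^2$, and set $A=[\ell,L-\ell]^2$.

\medskip\noindent
$\bullet$ {\bf Part 1: The periodic problem.}
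We view $\mu$ as a measure on $\T_L$. For $z\in A$, the measure $\mu_z$ is a Poisson process on $\T_\ell$. By translation invariance on $\T_\ell$, we have $\E[\EE_z']=\omega$. In particular, $\omega\prec1$.

Split $A$ along the grid $\ell\Z^2$ into $O(L^2/\ell^2)$ cells. The integral of $\EE_z'-\omega$ over a cell is centered and $O_\prec(\ell^2)$. Within each of the four parity classes of cells, these integrals are independent. The Marcinkiewicz--Zygmund inequality, whose constant grows like $\sqrt p$, gives
\begin{equation}\label{LLN}
\int_A(\EE_z'-\omega)\,dz\prec L\ell.
\end{equation}
The set $Q\setminus A$ has area $O(L\ell)$, and $\EE_z'\prec1$ there. Since $L\ell+L^2r/\ell\le2L^{19/10}$, Lemma \ref{LEM:loc} implies
\begin{equation}\label{local}
\int_A\EE_z\,dz=L^2\omega+O_\prec(L^{19/10}),\qquad W_{\T_L}(\mu,\rho)=L^2\omega+O_\prec(L^{19/10}).
\end{equation}
The error in Lemma \ref{LEM:split} is $O_\prec(L^{5/3})$, and \eqref{decT} follows.

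\medskip\noindent
$\bullet$ {\bf Part 2: The Neumann problem.}
Let $\mu^e$ be the even reflection of $\mu$ to $\T_{2L}$. A plan on $Q$ can be reflected, and a plan on $\T_{2L}$ can be pushed forward by the $1$-Lipschitz folding map onto $Q$. Hence $W_{\T_{2L}}(\mu^e,\bar\mu)=4\NN_Q(\mu)$. Since $\eta$ is radial, we also have $H(\mu^e)=4H_N(\mu)$.

On each of the four copies of $Q$, the measure $\mu^e$ is a Poisson process, so \eqref{LLN} holds on the corresponding copy of $A$. The remaining centers $z$ fill an area $O(L\ell)$, and $\EE_z'\prec1$ for them because $\mu^e$ is regular. By Lemma \ref{LEM:loc},
\[
W_{\T_{2L}}(\mu^e,\eta_r*\mu^e)=4L^2\omega+O_\prec(L^{19/10}).
\]
Lemma \ref{LEM:split} on $\T_{2L}$ now gives \eqref{decN}.

\medskip\noindent
$\bullet$ {\bf Part 3: The Dirichlet problem.}
Here $\ell=L^{5/6}$. Set $\eps=L^{-1/10}$. We construct an admissible pair for $\DD_Q$ outside a negligible event.

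We start with the short wavelengths. Let $\pi,f,g$ be as in Part 1, and let $\chi=\int_A\zeta_z\,dz$. Then $0\le\chi\le1$, $|\nabla^j\chi|\le C\ell^{-j}$, and $\dist(\supp\chi,\partial Q)\ge\frac78\ell$. Since $\chi\ge0$, we have $|\nabla\chi|^2\le2\|\nabla^2\chi\|_{L^\infty}\chi$, and hence
\[
|\chi(x)-\chi(y)|\le C\ell^{-1}\sqrt{\chi(y)}\,|x-y|+C\ell^{-2}|x-y|^2.
\]
Lemma \ref{LEM:pot} gives $\ell^{-2}\|g\|_{L^\infty}\prec L^{-1/6}$, so we may assume $C\ell^{-2}\|g\|_{L^\infty}\le\eps$. Write
\[
\chi(x)f(x)+\chi(y)g(y)=\chi(x)(f(x)+g(y))+(\chi(y)-\chi(x))g(y).
\]
The distance on $\T_L$ is at most the Euclidean one. By \eqref{dual} and Young's inequality, we therefore have, for the Euclidean distance on $Q$ and a suitable constant $C_1$,
\begin{equation}\label{D1}
\chi(x)f(x)+\widetilde g(y)\le(1+2\eps)|x-y|^2,\qquad\widetilde g:=\chi g-C_1\eps^{-1}\ell^{-2}\chi g^2.
\end{equation}
Integrating the same identity against $\pi$, and using Lemma \ref{LEM:pot} and \eqref{local}, we get
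\begin{equation}\label{D2}
\begin{split}
\int\chi f\,d\mu+\int\widetilde g\,\rho\,dy
&=\int_A\EE_z\,dz+O_\prec\Big(\frac{L^2r}\ell+\frac{L^2r^2}{\eps\ell^2}\Big)\\
&=L^2\omega+O_\prec(L^{19/10}).
\end{split}
\end{equation}
We also record that $\|\widetilde g\|_{L^1}\prec rL^2$.

We turn to the long wavelengths. Let $\Phi$ be the mean-zero solution on $\T_{2L}$ of $-\Delta\Phi=\eta_r*(\mu-dx)^o$, where the superscript denotes the reflection that is odd in each variable. The proof of \eqref{ap1} only uses \eqref{reg}, which holds for $(\mu-dx)^o$. Hence $\|\nabla^j\Phi\|_{L^\infty}\prec r^{1-j}$ for $j=1,2,3$. Moreover, $\Phi=0$ on $\partial Q$, $-\Delta\Phi=\rho-1$ at points of $Q$ farther than $r$ from $\partial Q$, and
\[
2\int_Q\Phi\,d(\mu-dx)-\int_Q|\nabla\Phi|^2dx=H_D(\mu).
\]
Let $w=L^{1/3}$. Choose a smooth cutoff $\vartheta$ on $Q$ which vanishes within distance $w$ of $\partial Q$, equals $1$ beyond distance $2w$, and satisfies $|\nabla^j\vartheta|\le Cw^{-j}$. Set $\Psi=\vartheta\Phi$, extended by zero outside $Q$. In the boundary layer of width $2w$, we have $|\Phi|\le2w\|\nabla\Phi\|_{L^\infty}\prec w$, and the number of points is $O_\prec(Lw)$. Therefore $\|\nabla\Psi\|_{L^\infty}\prec1$, $\|\nabla^2\Psi\|_{L^\infty}\prec w^{-1}$, and
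\begin{equation}\label{D3}
2\int\Psi\,d(\mu-dx)-\|\nabla\Psi\|_{L^2}^2=H_D(\mu)+O_\prec(Lw^2).
\end{equation}

We may assume that the Hessian of $\Psi$ has norm at most $\eps$. Then $S=\mathrm{id}+\nabla\Psi$ is a diffeomorphism of $Q$ equal to the identity near $\partial Q$. It moves points by $O_\prec(1)$, so we may also assume that $\Psi=\Phi$ near $S^{-1}(\supp\chi)$. By \eqref{push}, the density of $S_\#dy$ is $\rho+O_\prec(r^{-2})$, uniformly on $\supp\chi$. Consequently,
\begin{equation}\label{D4}
\int\widetilde g(S(y))\,dy=\int\widetilde g\,\rho\,dy+O_\prec(L^2r^{-1}).
\end{equation}

Finally, define
\[
F=\frac{\chi f}{1+2\eps}+2\Psi,\qquad G=\frac{\widetilde g\circ S}{1+2\eps}-2\Psi-|\nabla\Psi|^2.
\]
These functions are continuous and vanish on $\partial Q$. Applying \eqref{D1} at $(x,S(y))$ and then \eqref{shift}, we obtain $F(x)+G(y)\le(1+\eps)|x-y|^2$. Thus $(F,G)/(1+\eps)$ is admissible. By \eqref{D2}, \eqref{D3}, and \eqref{D4},
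\[
(1+\eps)\DD_Q(\mu)\ge\frac{L^2\omega}{1+2\eps}+H_D(\mu)-O_\prec(L^{19/10}).
\]
We have $\omega\prec1$, and $H_D(\mu)\prec L^2$ by \eqref{reg}. The factors involving $\eps$ thus contribute $O_\prec(L^{19/10})$, and \eqref{decD} follows. \qed

\end{document}
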